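\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\HH}{\mathfrak H}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\1}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp threshold for the wave equation with rough noise]{The sharp well-posedness threshold for the nonlinear stochastic wave equation driven by rough noise}
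\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the regularity of $\sigma$ needed for strong well-posedness of $\partial_t^2u=\partial_x^2u+\sigma(t,x,u)\dot W$ on the line, where $\dot W$ is white in time and fractional in space with Hurst parameter $H\in(1/4,1/2)$. There is a unique strong solution when $\sigma$ is Lipschitz and locally of class $C^{1/(2H)}$ in $u$. Neither $\sigma(t,x,0)=0$ nor decay of the initial data is required. For every $\gamma<1/(2H)$ we construct a bounded, uniformly positive $\sigma\in C^\gamma$ for which no strong solution exists and pathwise uniqueness fails. In particular, a Lipschitz coefficient is not enough. The counterexample extends to space-time white noise, with any $\gamma<1$.
\end{abstract}

\maketitle
{\hypersetup{hidelinks}\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

We study the one-dimensional stochastic wave equation
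\begin{equation}\label{SWE}
\begin{cases}
\partial_t^2u(t,x)=\partial_x^2u(t,x)+\sigma(t,x,u(t,x))\dot W(t,x),\quad t\in[0,T],\ x\in\RR,\\
u(0,x)=u_0(x),\qquad \partial_tu(0,x)=v_0(x),
\end{cases}
\end{equation}
where $\dot W=\partial_t\partial_xW$ and $W$ is the centered Gaussian field with covariance
\begin{equation}\label{cov}
\EE[W(t,x)W(s,y)]=\tfrac12(s\wedge t)\big(|x|^{2H}+|y|^{2H}-|x-y|^{2H}\big).
\end{equation}
Our main interest is in $H\in(\frac14,\frac12)$, where the noise is rougher in space than white noise. Affine coefficients were treated by Balan, Jolis and Quer-Sardanyons \cite{BJQ}. The first nonlinear result, due to Hu, Huang, L\^e, Nualart and Tindel \cite{HHLNT}, concerns the heat equation. It assumes that $\sigma(0)=0$ and that $\sigma'$ is bounded and Lipschitz. For heat equations the first condition was later removed with the help of weighted spaces \cite{HW,QW}. For \eqref{SWE}, Liu, Hu and Wang \cite[Theorem 2.6]{LHW} proved strong well-posedness under both conditions, for initial data that decay at infinity. As far as we know this remains the best result for nonlinear $\sigma$, and the recent work \cite{LW} relies on it. These papers leave open whether a Lipschitz coefficient suffices, as it does for white noise.

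We show that it does not, and we find the exact amount of extra regularity that is needed. For $\sigma=\sigma(u)$ and smooth initial data the answer is the following.
\begin{quote}
\emph{Let $H\in(\frac14,\frac12)$. Equation \eqref{SWE} has a unique strong solution for every Lipschitz $\sigma\in C^\gamma_{\rm loc}$ if and only if $\gamma\ge\frac1{2H}$.}
\end{quote}
The positive part includes the critical exponent and contains the well-posedness theorem of \cite{LHW}. It needs neither $\sigma(0)=0$ nor any condition at spatial infinity, and uniqueness holds among all continuous solutions. The negative part is given by the explicit coefficient $1+|u|^a\cos(|u|^{-b})$, with zero initial data.

The exponent can be predicted as follows. Suppose that $\sigma$ oscillates with frequency $\lambda$ and amplitude $\lambda^{-\gamma}$. Since $u$ is roughly $H$-H\"older, $\sigma(u)$ oscillates in space on the length $\lambda^{-1/H}$. Multiplied by $\dot W$, this oscillation acts like a white noise of size $\lambda^{\frac1{2H}-\gamma-1}$. The same effect underlies variance renormalisation \cite{Hai,DG}. Two solutions at distance much larger than $1/\lambda$ feel different noises of this size. These noises keep them further apart than $1/\lambda$ exactly when $\gamma<\frac1{2H}$.

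There are two main difficulties. At the critical exponent the estimate for the difference of two solutions diverges like $\log^{1/(2H)}(1/\ep)$, which is too much for the usual Gronwall argument. Because the equation is of second order in time, only the square root of this quantity enters the growth rate, and that is acceptable since $H>\frac14$. Below the critical exponent one must show that the difference $w$ of two solutions does not die out, and moment bounds cannot show this. We use the fact that the increments of $w$ along a characteristic are stochastic integrals over disjoint strips. If $w$ is large on a proportion $\rho$ of each strip, then it is large on a proportion of order $\sqrt\rho$ of each later characteristic. This gain absorbs all our losses and carries the separation from arbitrarily small times to a fixed time.

Oscillating coefficients were used to destroy uniqueness by Barlow \cite{Bar} for one-dimensional It\^o equations, and by Davie \cite{Dav} for rough differential equations, where the threshold is also the reciprocal of a H\"older exponent. See \cite{HR} for recent sharp examples with additive noise. Testing a solution against a slightly resampled noise is the noise sensitivity viewpoint described in \cite{Tsi}.

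Our construction also works for $H=\frac12$. For the heat equation with white noise, pathwise uniqueness holds for H\"older exponents above $\frac34$ \cite{MP} and at $\frac34$ \cite{LXY}, and it can fail below \cite{MMP}. We show that the wave equation has no such theorem for any exponent below $1$, even when $\sigma$ is uniformly positive. Degenerate counterexamples for a related second order ordinary equation were found in \cite{GLMNS}. For white noise on an interval and nondegenerate $\sigma$, Han \cite{Han} proved uniqueness in law above the exponent $\frac34$. We do not address uniqueness in law. Finally, the necessity of $H>\frac14$ is known for $\sigma(u)=u$ \cite{SSX,LHW}, and we extend it to nonlinear coefficients.

Section \ref{s2} states the results. Section \ref{s3} gives moment bounds on a light cone, and Section \ref{s4} proves existence and uniqueness. The counterexample is in Section \ref{s5}, and the case $H\le\frac14$ is in Section \ref{s6}. Appendices \ref{aA} and \ref{aB} contain two technical lemmas, and Appendix \ref{aC} treats white noise.

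We write $A\ls B$ if $A\le CB$, with $C$ independent of the variables being estimated. We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$, and
\[
\fD_rf(t,x)=f(t,x+r)-f(t,x),\qquad |(t,x)-(s,y)|=|t-s|+|x-y|.
\]

\section{Preliminaries and main results}\label{s2}

Let $(\Omega,\cF,(\cF_t),\PP)$ satisfy the usual conditions. A \emph{noise} is a continuous adapted centered Gaussian field $W$ with covariance \eqref{cov} whose increments after time $t$ are independent of $\cF_t$. For $0<H<\frac12$ and an interval $J$, put
\[
[f]_J^2=\iint_{J\times J}|f(x)-f(y)|^2|x-y|^{2H-2}dx\,dy,\qquad \|f\|_\HH^2=c_H[f]_\RR^2,
\]
where $c_H=H(\frac12-H)$. For $H=\frac12$ let $\HH=L^2(\RR)$. If $f$ is predictable and $\int_0^T\|f(s)\|_\HH^2ds<\infty$ a.s., then $\int_0^t\int_\RR f\,dW$ is a continuous local martingale with quadratic variation $\int_0^t\|f(s)\|_\HH^2ds$ \cite[Section 2]{HHLNT}. For such an integral $M$, we denote its total quadratic variation by $\langle M\rangle$. The Burkholder--Davis--Gundy inequality is abbreviated BDG.

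Let $G_t(x)=\frac12\1_{\{|x|<t\}}$ and
\[
I_0(t,x)=\frac12\big(u_0(x+t)+u_0(x-t)\big)+\frac12\int_{x-t}^{x+t}v_0(y)\,dy.
\]

\begin{defn}
A \emph{weak solution} of \eqref{SWE} consists of a filtered probability space, a noise $W$ and a continuous adapted field $u$ such that, for every $(t,x)\in[0,T]\times\RR$, almost surely
\[
u(t,x)=I_0(t,x)+\int_0^t\!\int_\RR G_{t-s}(x-y)\sigma(s,y,u(s,y))\,W(ds,dy),
\]
the integral being defined as above. It is \emph{strong} if $u$ is adapted to the completed filtration of $W$. \emph{Pathwise uniqueness} means that two solutions with the same filtration and noise coincide a.s.
\end{defn}

We use the following hypotheses. Each is required for all $R>0$, uniformly in $t\in[0,T]$.
\begin{enumerate}[label=\textbf{(H\arabic*)},leftmargin=3em]
\item\label{H1} $\sigma$ is continuous, and for $|x|,|y|\le R$ and all $u,v$,
\[
|\sigma(t,x,u)-\sigma(t,y,v)|\le C_R\big(|u-v|+(1+|u|)|x-y|^H\big).
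\]
\item\label{H2} $I_0$ is continuous, and for some $\alpha\in(\frac12-H,H]$ we have $[I_0(t,\cdot)]_J\le C_R|J|^\alpha$ for all intervals $J\subset[-R,R]$.
\item\label{H3} For some $\theta\in(0,1]$ and all $|x|,|y|,|u|,|v|\le R$,
\[
|\partial_u\sigma(t,x,u)-\partial_u\sigma(t,y,v)|\le C_R\big(|u-v|+|x-y|^H\big)^\theta.
\]
\end{enumerate}

\begin{thm}\label{T1}
Let $H\in(\frac14,\frac12)$ and assume \ref{H1} and \ref{H2}. Then \eqref{SWE} has a weak solution such that $u-I_0$ is a.s.\ locally H\"older continuous of every order less than $\alpha$.
\end{thm}

\begin{thm}\label{T2}
In the setting of Theorem \ref{T1}, assume in addition one of the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $I_0$ is locally $H$-H\"older in $x$, uniformly in $t$, and \ref{H3} holds with $\theta=\frac1{2H}-1$.
\item \ref{H3} holds with $\theta=1$.
\end{enumerate}
Then pathwise uniqueness holds and \eqref{SWE} has a strong solution.
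\end{thm}

In case (a), \ref{H2} holds automatically with $\alpha=H$. Case (b) contains the existence and uniqueness statement of \cite[Theorem 2.6]{LHW}. Indeed, the assumptions on $\sigma$ there imply \ref{H1} and \ref{H3} with $\theta=1$. The assumption on the data there is that $I_0$ lies in a space $\mathcal Z^p(T)$ with $p>\frac2{4H-1}$. It says in particular that $I_0$ is continuous and that $\int\|\fD_rI_0(t,\cdot)\|_{L^p(\RR)}^2|r|^{2H-2}dr$ is bounded in $t$. By H\"older's inequality this gives \ref{H2} with $\alpha=\min(H,\frac12-\frac1p)$ as soon as $p>\frac1H$, and $\frac1H<\frac2{4H-1}$.

\begin{thm}\label{T3}
Let $H\in(\frac14,\frac12)$ and $1<\gamma<\frac1{2H}$, and let $b$ be large enough. Let $\sigma:\RR\to\RR$ be Lipschitz, with
\[
\sigma(u)=1+|u|^{\gamma(b+1)}\cos(|u|^{-b})\qquad\text{for $u$ near }0.
\]
Let $u_0,v_0$ be smooth and vanish near the origin. Then, for every $T>0$, equation \eqref{SWE} has a weak solution but no strong solution, and pathwise uniqueness fails. One can choose $\sigma\in C^\gamma(\RR)$ with $\frac12\le\sigma\le\frac32$.
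\end{thm}

One can also choose $\sigma(-1)=0$, $v_0=0$ and $u_0+1$ compactly supported. The equation for $u+1$ is then a counterexample in which the coefficient vanishes at zero and the data are compactly supported, as in \cite{LHW}.

\begin{thm}\label{T4}
Let $H=\frac12$ and $\gamma\in(0,1)$. There is $\sigma\in C^\gamma(\RR)$ with $\frac12\le\sigma\le\frac32$ such that, for $u_0=v_0=0$ and every $T>0$, equation \eqref{SWE} has a weak solution but no strong solution, and pathwise uniqueness fails.
\end{thm}

\begin{thm}\label{T5}
Let $0<H\le\frac14$, let $\sigma\in C^1(\RR)$ and let $I_0$ be continuous. If $\sigma(u_0(x_0))\,\sigma'(u_0(x_0))\ne0$ for some $x_0$, then \eqref{SWE} has no weak solution for any $T>0$.
\end{thm}

\section{Uniform moment bounds}\label{s3}

All estimates take place in a backward light cone. Fix $(t_0,x_0)$ with $t_0\le T$ and let
\[
J_s=[x_0-t_0+s,\ x_0+t_0-s],\qquad \Delta=\{(s,y):0\le s\le t_0,\ y\in J_s\}.
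\]
Let $\Delta_t=\Delta\cap\{s\le t\}$. We abbreviate $\sigma(s,y,u(s,y))$ to $\sigma(u)$.

\subsection{The stochastic convolution}
Integrating out the variable that lies outside $J=(p,p')$ gives
\begin{equation}\label{loc}
\|\1_Jf\|_\HH^2=c_H[f]_J^2+H\int_Jf(y)^2\big((y-p)^{2H-1}+(p'-y)^{2H-1}\big)dy.
\end{equation}
The last term is at most $|J|^{2H}\sup_Jf^2$. This splitting is also used in \cite{LW}. The same computation shows that
\begin{equation}\label{edge}
\|f\|_\HH^2\ge\tfrac12|J|^{2H}\inf_Jf^2\qquad\text{if $f=0$ to the right of $J$.}
\end{equation}
For $z=(t,x)\in\Delta$ write
\[
G_z(s,y)=G_{t-s}(x-y),\qquad \Phi_F(z)=\int_0^t\!\int_\RR G_zF\,dW.
\]
For $z'=(t',x')\in\Delta$, the function $2(G_z-G_{z'})(s,\cdot)$ is a.e.\ a sum of at most two functions $\pm\1_J$, with $J\subset J_s$ and $|J|\le2|z-z'|$. Hence, for $q\ge2$,
\begin{equation}\label{inc}
\begin{split}
\|\Phi_F(z)-\Phi_F(z')\|_q^2&\ls\|\langle\Phi_F(z)-\Phi_F(z')\rangle\|_{q/2}\\
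&\ls\int_0^{t\vee t'}\sup_{J\subset J_s,\ |J|\le2|z-z'|}\big\|\,\|\1_JF(s)\|_\HH\big\|_q^2\,ds.
\end{split}
\end{equation}
For spatial increments we have, a.e.\ and for $r>0$,
\begin{equation}\label{two}
G_{t-s}(x+r-\cdot)-G_{t-s}(x-\cdot)=\tfrac12\big(\1_{(x,x+r)+(t-s)}-\1_{(x,x+r)-(t-s)}\big).
\end{equation}

\begin{lem}\label{avg}
Let $H\in(\frac14,\frac12)$, $s<t\le t_0$, and let $J\subset J_t$ be an interval. Then
\begin{equation}\label{avg1}
\int_{J_t}\|G_{t-s}(x-\cdot)f\|_\HH^2dx\ls(t-s)[f]_{J_s}^2+\|f\|_{L^2(J_s)}^2
\end{equation}
and
\begin{multline}\label{avg2}
\iint_{J\times J}\big\|\big(G_{t-s}(x-\cdot)-G_{t-s}(x'-\cdot)\big)f\big\|_\HH^2|x-x'|^{2H-2}dx\,dx'\\
\ls|J|^{2H}[f]_{J_s}^2+|J|^{4H-1}\sum_\pm\|f\|^2_{L^2(J\pm(t-s))}.
\end{multline}
\end{lem}

\begin{proof}
A given pair of points lies in $(x,x+r)$ for a set of $x$ of measure at most $r$. So \eqref{loc} gives, for any interval $I$,
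\[
\int_{\{x:\,(x,x+r)\subset I\}}\|\1_{(x,x+r)}f\|_\HH^2dx\le c_Hr[f]_I^2+r^{2H}\|f\|_{L^2(I)}^2.
\]
Taking $r=2(t-s)$ and $I=J_s$ proves \eqref{avg1}. For \eqref{avg2}, use \eqref{two}, take $I=J\pm(t-s)$, and integrate against $r^{2H-2}dr$ over $(0,|J|)$.
\end{proof}

\subsection{Bounds for solutions}
Assume $H\in(\frac14,\frac12)$, \ref{H1} and \ref{H2}, and fix $\alpha'\in(\frac12-H,\alpha)$. Since $2\alpha'+2H>1$, we have $[\varphi]_J\ls|J|^{\alpha'+H}\|\varphi\|_{C^{\alpha'}}$. Thus \eqref{loc} gives, for $J\subset J_s$,
\begin{equation}\label{nem}
\begin{split}
\|\1_J\sigma(s,\cdot,I_0(s)+\varphi)\|_\HH&\ls|J|^\alpha\big(1+\sup\nolimits_J|\varphi|\big)+[\varphi]_J\\
&\ls|J|^\alpha\big(1+\|\varphi\|_{C^{\alpha'}(J_s)}\big).
\end{split}
\end{equation}

\begin{prop}\label{apriori}
For every $q\ge2$ there is a constant $C$ such that every weak solution satisfies
\[
\big\|\,\|u-I_0\|_{C^{\alpha'}(\Delta)}\big\|_q\le C,\qquad \big\|\,\|\1_J\sigma(u(s))\|_\HH\big\|_q\le C|J|^\alpha\quad(J\subset J_s).
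\]
\end{prop}

\begin{proof}
By \eqref{nem} it suffices to prove the first bound, and we may take $q$ large.

\smallskip\noindent\textbf{Step 1.} The integral defining $u(t_0,x_0)$ exists, so $\int_0^{t_0}[\sigma(u(s))]_{J_s}^2ds<\infty$ a.s.\ by \eqref{loc}. Let $\chi(s)$ be the indicator of the event
\[
\sup\nolimits_{\Delta_s}|u|+\int_0^s[\sigma(u(s'))]_{J_{s'}}^2ds'\le K,
\]
and put $F=\chi\sigma(u)$. Then $\Phi_F(s,\cdot)=u(s,\cdot)-I_0(s,\cdot)$ on $J_s$ whenever $\chi(s)=1$. The function $(x,x')\mapsto\Phi_F(s,x)-\Phi_F(s,x')$ is the terminal value of a martingale in the Hilbert space $L^2(J^2,|x-x'|^{2H-2}dx\,dx')$. By \eqref{avg2} its quadratic variation is at most $C_K|J|^{2H}$. So BDG gives $\|[\Phi_F(s)]_J\|_q\le C_K|J|^H$. The first line of \eqref{nem} now yields $\|\,\|\1_JF(s)\|_\HH\|_q\le C_K|J|^\alpha$. By \eqref{inc} and Kolmogorov's criterion, $Y(t)=\|\Phi_F\|_{C^{\alpha'}(\Delta_t)}$ has finite moments.

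\smallskip\noindent\textbf{Step 2.} By \eqref{nem}, $\|\1_JF(s)\|_\HH\le C|J|^\alpha(1+Y(s))$ with $C$ independent of $K$. Apply \eqref{inc} and Kolmogorov's criterion to $\Phi_{F\1_{[0,t]}}$ on $\Delta$. This gives
\[
\|Y(t)\|_q^2\le C\int_0^t\big(1+\|Y(s)\|_q^2\big)ds.
\]
Use Gronwall's lemma and let $K\to\infty$.
\end{proof}

\section{Well-posedness}\label{s4}

\subsection{Existence}
The next proposition contains Theorem \ref{T1}.

\begin{prop}\label{exist}
Under the hypotheses of Theorem \ref{T1} there is a weak solution with the stated regularity. If pathwise uniqueness holds, there is a strong solution.
\end{prop}

\begin{proof}
Extend $\sigma$ and $I_0$ to $t>T$ by their values at $T$. Section \ref{s3} did not use the special form of $I_0$, so it now applies to all cones. On the successive time intervals $[k/n,(k+1)/n]$ define
\[
\Phi_n=\Phi_{F_n},\qquad F_n(s,y)=\sigma\big(s,y,I_0(s,y)+\Phi_n((s-\tfrac1n)_+,y)\big).
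\]
By induction on $k$, using \eqref{inc} and \eqref{nem}, the norm $\|\Phi_n\|_{C^{\alpha'}(\Delta)}$ has finite moments for each cone. Step 2 above bounds these moments uniformly in $n$, for every $\alpha'<\alpha$. So the laws of $(\Phi_n,W)$ are tight for locally uniform convergence. By Skorokhod's theorem, copies of a subsequence converge a.s.\ to a pair $(\Phi,W)$, and $W$ is a noise for the filtration of this pair.

By interpolation, $\Phi_n((\cdot-\frac1n)_+,\cdot)\to\Phi$ in probability in $C^{\alpha'}(\Delta)$. Put $F=\sigma(I_0+\Phi)$. Along an a.s.\ convergent subsequence, \ref{H1} bounds the spatial increments of $F_n$ by a random multiple of $|I_0(s,y)-I_0(s,y')|+|y-y'|^{\alpha'}$. Dominated convergence in \eqref{loc} gives $\int\|G_z(F_n-F)\|_\HH^2ds\to0$ in probability. When the driving Wiener processes converge in probability and the integrands converge in probability in $L^2(ds;\HH)$, the stochastic integrals converge in probability \cite[Lemma 2.1]{DGT}. Hence $I_0+\Phi$ is a weak solution.

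Now apply the same argument to $(\Phi_n,\Phi_m,W)$ along any two subsequences. Under pathwise uniqueness, every limit law of $(\Phi_n,\Phi_m)$ on $[0,T]\times\RR$ is carried by the diagonal. By \cite[Lemma 1.1]{GK} this implies that $\Phi_n$ converges in probability on the original space. The limit gives a strong solution.
\end{proof}

\subsection{Pathwise uniqueness}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $u$ and $v$ be solutions with the same noise. By Proposition \ref{exist} it suffices to show that they agree on an arbitrary cone $\Delta$.

\smallskip\noindent\textbf{Step 1: localization.} Put $\omega(r)=r^H\log^{1/2}(e+1/r)$ in case (a), and $\omega(r)=r^{\alpha'}$ in case (b). Then $u-I_0$ and $v-I_0$ a.s.\ have a random multiple of $\omega$ as a modulus of continuity on $\Delta$. In case (b) this is Proposition \ref{apriori}. In case (a) we have $\alpha=H$. Stop the integrand $\sigma(u)$ when $\|u-I_0\|_{C^{\alpha'}(\Delta_s)}$ exceeds $K$. By \eqref{nem} the stopped convolution $\Phi$ satisfies $\langle\Phi(z)-\Phi(z')\rangle\le C_K|z-z'|^{2H}$. Its increments are therefore sub-Gaussian with scale $|z-z'|^H$, and dyadic chaining gives the modulus $\omega$. Let $K\to\infty$.

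As in \cite{HHLNT,LHW}, we now stop the solutions. Let $\chi(s)$ be the indicator of the event that, on $\Delta_s$, we have $|u|,|v|\le K$ and the spatial increments of $u-I_0$ and $v-I_0$ are bounded by $K\omega$. This process is predictable and nonincreasing, and a.s.\ $\chi(t_0)=1$ for large $K$. Put
\[
F=\chi\,(\sigma(u)-\sigma(v)),\qquad w=\Phi_F.
\]
Then $w(s)=u(s)-v(s)$ whenever $\chi(s)=1$. From now on constants may depend on $K$. Define the bounded functions
\begin{gather*}
\fJ_0(t)=\EE\big([F(t)]_{J_t}^2\big),\qquad \fJ_1(t)=\EE\|w(t)\|_{L^2(J_t)}^2,\\
\fJ_2(t)=\EE\big([w(t)]_{J_t}^2\big)+\sup_{y\in J_t}\EE\,w(t,y)^2.
\end{gather*}
Since $|F|\ls|w|$, the It\^o isometry, Lemma \ref{avg} and \eqref{loc} give
\[
\fJ_1(t)\ls\int_0^t\big((t-s)\fJ_0(s)+\fJ_1(s)\big)ds,\qquad \fJ_2(t)\ls\int_0^t\big(\fJ_0(s)+\fJ_2(s)\big)ds.
\]
By Gronwall's lemma,
\begin{equation}\label{J12}
\fJ_1(t)\ls\int_0^t(t-s)\fJ_0(s)\,ds,\qquad \fJ_2(t)\ls\int_0^t\fJ_0(s)\,ds.
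\end{equation}
So it is enough to prove that $\fJ_0=0$.

\smallskip\noindent\textbf{Step 2: case (b).} We have $F=\chi w\int_0^1\partial_u\sigma(s,y,v+\xi(u-v))\,d\xi$. Omitting the time variable, \ref{H3} gives in both cases
\begin{equation}\label{four}
|F(y)-F(y')|\ls|w(y)-w(y')|+|w(y)|\big(|I_0(y)-I_0(y')|+\omega(|y-y'|)\big)^\theta.
\end{equation}
If $\theta=1$, square, take expectations and integrate. The quantities $[I_0(t)]_{J_t}$ and $\int_0^{2t_0}\omega(r)^2r^{2H-2}dr$ are bounded, so $\fJ_0\ls\fJ_2$. By \eqref{J12}, $\fJ_0=0$.

\smallskip\noindent\textbf{Step 3: case (a).} Now $|I_0(y)-I_0(y')|\ls\omega(|y-y'|)$ and $2H\theta=1-2H$. Let $\ep>0$ be small. We use \eqref{four} for $|y-y'|>\ep$, and the bound $|F(y)-F(y')|\ls\omega(|y-y'|)$ for $|y-y'|\le\ep$. With $\kappa=2H-\frac12>0$,
\[
\int_\ep^{2t_0}\omega(r)^{2\theta}r^{2H-2}dr\ls L:=\log^{1/(2H)}(1/\ep),\qquad \int_0^\ep\omega(r)^2r^{2H-2}dr\ls\ep^\kappa.
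\]
Therefore $\fJ_0\ls\ep^\kappa+\fJ_2+L\fJ_1$, and \eqref{J12} gives
\[
\fJ_0(t)\le C\ep^\kappa+C\int_0^t\big(1+L(t-s)\big)\fJ_0(s)\,ds.
\]
For $\Lambda>0$, the number $m=\sup_te^{-\Lambda t}\fJ_0(t)$ thus satisfies $m\le C\ep^\kappa+C(\Lambda^{-1}+L\Lambda^{-2})m$. Taking $\Lambda=C'\sqrt L$ with $C'$ large, we obtain
\[
\fJ_0(t)\le2C\ep^\kappa\exp\big(C't_0\log^{1/(4H)}(1/\ep)\big).
\]
Since $4H>1$, the right side tends to $0$ with $\ep$.
\end{proof}

\section{Necessity of \texorpdfstring{$\gamma\ge\frac1{2H}$}{gamma >= 1/(2H)}}\label{s5}

This section proves Theorem \ref{T3}. By Proposition \ref{exist}, we only have to show that there is no strong solution. We make no attempt to optimize the numerical exponents.

\subsection{The coefficient and the two solutions}
Put $\beta=\frac12-H$, $\nu=\frac12+H$ and $\mu=\frac1{2H}-\gamma\in(0,1)$. Fix $b$ such that
\begin{equation}\label{bcond}
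\nu(b+1)\min(\mu\beta,1-\mu)\ge500.
\end{equation}
Let $a=\gamma(b+1)$, $\eta=1/(b+1)$ and $g=\sigma-1$. Note that $\nu+\eta<1$. We have
\begin{equation}\label{gb}
|g(x)|\ls|x|^a,\qquad |g'(x)|\ls|x|^{a-b-1},\qquad |g''(x)|\ls|x|^{a-2b-2}.
\end{equation}
The first two bounds hold a.e.\ on $\RR$, and the third holds near $0$. Using the third when $|x-y|\le|x|^{b+1}$ and the second otherwise, we see that $g'$ is $(\gamma-1)$-H\"older near $0$. A smooth cutoff gives the last assertion of the theorem.

In this section $t$ is a small number of the form $2^{-n}$, which serves as a time scale. We attach to it the quantities
\[
\lambda=t^{-\nu(b+1)},\quad A=\lambda^{-\gamma},\quad \ell=\lambda^{-1/H},\quad S=A\ell^{-\beta}=\lambda^{\mu-1},\quad h=t^{100}.
\]
At times of order $t$ the solution has size $t^\nu$. At that height $g$ has frequency $\lambda$ and amplitude $A$, and $S$ is the size of the effective white noise. By \eqref{bcond},
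\begin{equation}\label{small}
\lambda^{-\mu\beta}\le t^{500},\qquad \lambda^{-1}\le S\le t^{500},\qquad \ell\le\lambda^{-2}\le t^{1000}.
\end{equation}

Suppose that a strong solution exists, and write it as $u=\Psi(W)$ with $\Psi$ measurable. Let $W'$ be an independent copy of $W$, and use the filtration of $(W,W')$. Let $\tau$ be a small power of $2$, and let $\ep$ be the value of $Sh^\beta$ at the scale $t=4\tau$. Define a noise $\widetilde W$ by
\[
d\widetilde W=\sqrt{1-\ep^2}\,dW+\ep\,dW'\ \text{ on }[0,\tau],\qquad d\widetilde W=dW\ \text{ after }\tau.
\]
Then $v=\Psi(\widetilde W)$ solves \eqref{SWE} with the noise $\widetilde W$. Put $w=u-v$ and $F=g(u)-g(v)$, so that
\begin{equation}\label{weq}
w(z)=\Phi_F(z)+\int_0^\tau\!\int_\RR G_z\,\sigma(v)\big((1-\sqrt{1-\ep^2})\,dW-\ep\,dW'\big).
\end{equation}
The fields $W$ and $\widetilde W$ have the same law, and $\widetilde W\to W$ pointwise in $L^2(\Omega)$ as $\tau\to0$. Approximating $u(z)$ in $L^2(\Omega)$ by bounded continuous functions of finitely many values of $W$, we get
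\begin{equation}\label{stable}
\lim_{\tau\to0}\EE\,w(z)^2=0\qquad\text{for every }z.
\end{equation}
We will contradict this.

Choose a cone $\Delta$ with apex $(t_0,0)$ on which $I_0=0$. We consider scales $4\tau\le t\le t_0/4$, and all constants are independent of $t$ and $\tau$. An assertion holds \emph{with high probability} (w.h.p.) if, for every $k$, it fails with probability at most $C_kt^k$, uniformly in $\tau$ and in any deterministic parameters. This notion is stable under intersections of $t^{-C}$ events. If $\|X\|_q\le C_qB$ for all $q$, then $|X|\le t^{-c}B$ w.h.p.\ for every $c>0$.

By Proposition \ref{apriori}, the $C^{1/4}(\Delta)$ norms of $u$ and $v$ are w.h.p.\ at most $1/t$. Suppose that an inequality between values of these fields holds w.h.p.\ at each fixed choice of points, with a margin that is a power of $t$. A union bound over a fine enough net then shows that w.h.p.\ it holds at all points simultaneously. We call this the \emph{net argument}.

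\subsection{Size of the solutions}

\begin{lem}\label{upper}
Let $q\ge2$, $z,z'\in\Delta_t$, $d=|z-z'|$, $s\le t$ and $J\subset J_s$. Then
\begin{gather}
\|u(z)\|_q\ls t^\nu,\qquad \|u(z)-u(z')\|_q\ls\|\langle u(z)-u(z')\rangle^{1/2}\|_q\ls t^{1/2}d^H,\label{ub1}\\
\big\|\,\|\1_Jg(u(s))\|_\HH\big\|_q\ls A|J|^H+S|J|^{1/2},\label{ub2}
\end{gather}
and the same bounds hold for $v$. Moreover,
\begin{equation}\label{ub3}
\|\langle w(z)-w(z')\rangle^{1/2}\|_q\ls t^{1/2}S\big(d^{1/2}+h^\beta d^H\big).
\end{equation}
\end{lem}

\begin{proof}
Proposition \ref{apriori} with $\alpha=H$ and \eqref{inc} give \eqref{ub1}. By \eqref{gb} and H\"older's inequality,
\[
\|g(u(s,y))\|_q\ls A,\qquad \|\fD_rg(u)(s,y)\|_q\ls A\min(1,\lambda|r|^H).
\]
Since $\int_\RR\min(1,\lambda^2|r|^{2H})|r|^{2H-2}dr\ls\ell^{-2\beta}$, the bound \eqref{ub2} follows from \eqref{loc} and Minkowski's inequality. Finally, $A\le Sh^\beta$ because $\ell\le h$, and $\ep\le Sh^\beta$ because $Sh^\beta$ increases with $t$. So \eqref{ub3} follows from \eqref{weq} and \eqref{inc}.
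\end{proof}

By the net argument, w.h.p.\ the following hold for all $z,z'\in\Delta_t$, with $d=|z-z'|$:
\begin{equation}\label{U}
\begin{gathered}
|u(z)|,|v(z)|\le t^{\nu-\eta},\qquad |w(z)|\le S,\\
|u(z)-u(z')|\le(d\vee\ell^2)^H,\qquad |w(z)-w(z')|\le S(d\vee\ell^2)^H,\\
|w(z)-w(z')|\le Sh^{1/2}\quad\text{if }d\le2h.
\end{gathered}
\end{equation}
In particular, $\sigma(u),\sigma(v)\ge\frac12$ on $\Delta_t$. Let
\[
\cD_t=\{(s,y):t/2\le s\le t,\ |y|\le t_0/2-s\}.
\]
A \emph{characteristic segment} of duration $l$ is a set $\{z+se:0\le s\le l\}$ with $e=(1,\pm1)$.

\begin{lem}\label{line}
W.h.p., every characteristic segment of duration $t/2$ in $\cD_t$ contains a point $(s,y)$ with $s\le3t/4$ and $|u(s,y)|\ge2t^{\nu+\eta}$.
\end{lem}

\begin{proof}
Fix a segment and an integer $k$. Let $z_j$ be the point of the segment at time $s_j=t/2+jt/(4k)$, for $0\le j\le k$. Let $Z=\Phi_1$. Given $\cF_{s_{j-1}}$, the variable $Z(z_j)$ is Gaussian with standard deviation $c(t/k)^\nu$. So the probability that $|Z(z_j)|\le4t^{\nu+\eta}$ for all $1\le j\le k$ is at most $C_kt^{k\eta}$. By \eqref{ub2}, $|u(z_j)-Z(z_j)|\le S$ w.h.p. Since $k$ is arbitrary, w.h.p.\ the segment contains a point with $s\le 3t/4$ and $|u|\ge3t^{\nu+\eta}$. Apply the net argument.
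\end{proof}

\subsection{Separated solutions feel different noises}
A \emph{cell} is a square of the grid $h^4\mathbb Z^2$ contained in $[t/2,t]\times[-t_0/2,t_0/2]$. We call a point \emph{good} if
\[
|u|\ge t^{\nu+\eta}\quad\text{and}\quad|w|\ge hS
\]
at that point. Since $hS$ is much larger than $1/\lambda$, the phases of $g(u)$ and $g(v)$ at a good point should be unrelated. This is the content of the next lemma, which is proved in Appendix \ref{aB}.

\begin{lem}\label{phase}
W.h.p., in every cell $Q$ the good points at which $|g'(u)-g'(v)|<t^6A\lambda$ form a set of measure at most $t|Q|$.
\end{lem}

Put $r_0=(t^9/\lambda)^{1/H}$. By \eqref{small}, $\ell^2\le r_0\le\ell$.

\begin{lem}\label{energy}
W.h.p., every cell $Q$ consisting of good points satisfies
\[
\int_Q\int_{r_0}^{2r_0}|\fD_rF(z)|^2r^{2H-2}dr\,dz\gs t^{32}S^2|Q|.
\]
\end{lem}

\begin{proof}
\textbf{Step 1.} We claim that w.h.p., for all cells $Q$ and all $r\in[r_0,2r_0]$,
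\begin{equation}\label{rough}
\int_Q|\fD_ru|\,dz\ge2t\,r^H|Q|.
\end{equation}
Let $N=\lfloor h^4/(2r_0)\rfloor\ge t^{-500}$ and fix $(s,y)\in Q$. Apply Lemma \ref{mart} to the integrals $\fD_ru(s,y+ir)$, $0\le i<N$. Its support condition holds by \eqref{two}. By \eqref{edge} and \eqref{U}, w.h.p.\ all their quadratic variations are at least $ctr^{2H}$. By \eqref{ub1} and BDG, the error term $X$ of that lemma satisfies $\|X\|_q\ls N^{-1/2}r^H$. So w.h.p.
\[
\frac1N\sum_{i<N}|\fD_ru(s,y+ir)|\gs t^{1/2}r^H,
\]
and by the net argument this holds for all $s,y,r$ at once. Integrate over $s$, and over $y$ in the leftmost interval of length $r$ of the cell. Since $h^4/3\le Nr\le h^4$, we get \eqref{rough} for small $t$.

\smallskip\noindent\textbf{Step 2.} For $\frac12t^{\nu+\eta}\le|x|\le2t^{\nu-\eta}$, the bounds \eqref{gb} give $|g'(x)|\ls A\lambda/t$ and $|g''(x)|\ls A\lambda^2/t$. By \eqref{U} we have $|\fD_ru|\le r^H$ and $|\fD_rw|\le Sr^H$. Also $\lambda r^H\le2t^9$. At a good point, Taylor's formula therefore gives
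\[
\fD_rF=\big(g'(u)-g'(v)\big)\fD_ru+O(t^8A\lambda r^H).
\]
The exceptional set of Lemma \ref{phase} contributes at most $tr^H|Q|$ to the integral in \eqref{rough}. Hence
\[
\int_Q|\fD_rF|\,dz\ge(t^7-Ct^8)A\lambda r^H|Q|\gs t^{16}A|Q|.
\]
Apply the Cauchy--Schwarz inequality and integrate in $r$, using $A^2r_0^{2H-1}\ge A^2\ell^{-2\beta}=S^2$.
\end{proof}

\subsection{Propagation from scale to scale}
Consider the following two events.
\begin{itemize}[leftmargin=3em]
\item[$\cE_t$:] On every characteristic segment of duration $t^4$ in $\cD_t$, we have $|w|\ge2hS$ for a set of times of measure at least $t^{48}$.
\item[$\cV_t$:] We have $\langle w(z+he)-w(z)\rangle\ge t^{82}S^2h$ whenever $e=(1,\pm1)$ and $z,z+he\in\cD_t$.
\end{itemize}

\begin{prop}\label{step}
The event $\cV_{4\tau}$ holds w.h.p.\ at the scale $t=4\tau$. At every scale $t\ge4\tau$, w.h.p.\ $\cV_t$ implies $\cE_t$, and $\cE_t$ implies $\cV_{2t}$.
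\end{prop}

\begin{proof}
By symmetry we take $e=(1,1)$. For $z=(s,y)$ and $l>0$, the backward cone of $z+le$ contains that of $z$. At a time $s'\le s$ their difference is the interval
\begin{equation}\label{strip}
J(s')=(y+s-s',\ y+s-s'+2l).
\end{equation}

\smallskip\noindent\textbf{Step 1: the first scale.} Let $t=4\tau$ and $l=h$. Keep only the integral against $W'$ in \eqref{weq}. By \eqref{edge} and \eqref{U}, the quadratic variation in $\cV_t$ is at least a constant times $\tau\ep^2h^{2H}=\tau S^2h$. For small $t$ this exceeds $t^{82}S^2h$.

\smallskip\noindent\textbf{Step 2: $\cV_t$ implies $\cE_t$.} Let $N=t^4/(2h)$ and $\rho=t^{41}Sh^{1/2}$. Fix points $z_i=z_0+ihe\in\cD_t$, $0\le i\le N$. Their cones are nested, so the integrands of the increments $w(z_i)-w(z_{i-1})$ have disjoint supports. On $\cV_t$ each increment has quadratic variation at least $\rho^2$. Apply Lemma \ref{mart}. By \eqref{ub3}, its error term satisfies
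\[
\|X\|_q\ls N^{-1/2}Sh^{1/2}\ls t^7\rho.
\]
Together with the net argument, this shows that w.h.p.\ on $\cV_t$, for all choices of $z_0$,
\[
\frac1N\sum_{i=1}^N|w(z_i)-w(z_{i-1})|\ge\frac\rho4.
\]
By \eqref{U} each term is at most $Sh^{1/2}=t^{-41}\rho$. So at least $t^{41}N/8$ terms exceed $\rho/8$. Consequently at least $t^{41}N/16$ of the points $z_i$ satisfy
\[
|w(z_i)|\ge\rho/16=t^{91}S/16\ge2hS.
\]
Given a segment of duration $t^4=2Nh$, let $z_0$ run through its initial piece of duration $h$. We find $|w|\ge2hS$ for a set of times of measure at least $t^{41}Nh/16=t^{45}/32\ge t^{48}$.

\smallskip\noindent\textbf{Step 3: $\cE_t$ implies $\cV_{2t}$.} Assume $\cE_t$, \eqref{U} and the conclusions of Lemmas \ref{line} and \ref{energy} at the scale $t$. Let $l=(2t)^{100}$ and $z,z+le\in\cD_{2t}$. The intervals \eqref{strip} with $s'\in[t/2,t]$ form a strip $\Sigma\subset\cD_t$ whose sides are characteristic segments. Since $t/2>\tau$, \eqref{weq} and \eqref{loc} give
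\begin{equation}\label{qv}
\langle w(z+le)-w(z)\rangle\gs\int_{t/2}^t[F(s')]_{J(s')}^2ds'.
\end{equation}
The central line of $\Sigma$ contains a point, at a time $s_*\le3t/4$, where $|u|\ge2t^{\nu+\eta}$. Let $P$ be the set of points of $\Sigma$ with time in $[s_*,s_*+t^4]$ and horizontal distance at most $l/2$ from the central line. It is a union of characteristic segments of duration $t^4$. So $\cE_t$ shows that $P'=P\cap\{|w|\ge2hS\}$ has area at least $lt^{48}$.

Let $Q$ be a cell that meets $P'$. By \eqref{U} and $4H>1>\nu+\eta$, on $Q$ we have
\[
|u|\ge2t^{\nu+\eta}-Ct^{4H}\ge t^{\nu+\eta},\qquad |w|\ge2hS-S(2h^4)^H\ge hS.
\]
Thus $Q$ consists of good points. Moreover, $Q$ and its horizontal translates by at most $2r_0$ lie in $\Sigma$. Summing Lemma \ref{energy} over these cells, we see that the right side of \eqref{qv} is at least $ct^{80}S^2h$. The values of $S^2h$ at the scales $t$ and $2t$ differ by a constant factor. Hence $\cV_{2t}$ holds when $t$ is small.
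\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $t_1$ be a small power of $2$. By Proposition \ref{step},
\[
\PP(\cE_{t_1}^c)\le\sum_{4\tau\le t\le t_1}Ct\le2Ct_1,
\]
where the sum runs over powers of $2$. Fix $t_1$ so that this is at most $\frac12$, and fix a characteristic segment of duration $t_1^4$ in $\cD_{t_1}$. The integral of $\EE\,w^2$ along this segment is then bounded below by a positive constant independent of $\tau$. By \eqref{stable}, \eqref{ub1} and dominated convergence, the same integral tends to $0$ with $\tau$. This contradiction shows that there is no strong solution.
\end{proof}

\section{Necessity of \texorpdfstring{$H>\frac14$}{H > 1/4}}\label{s6}

\begin{proof}[Proof of Theorem \ref{T5}]
Suppose that $u$ is a weak solution. Choose a bounded open interval $U$ containing $u_0(x_0)$ on which $|\sigma|$ and $|\sigma'|$ are bounded below. For a small cone $\Delta$ with apex $(t_0,x_0)$ and a large $K$, the event
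\[
E=\Big\{u(\Delta)\subset U,\ \int_0^{t_0}[\sigma(u(s))]_{J_s}^2ds\le K\Big\}
\]
has positive probability. On $E$ we have $\int_0^{t_0}[u(s)]_{J_s}^2ds\ls K$.

Fix $s\in[t_0/4,t_0/2]$, a small $r>0$ and $y\in[x_0,x_0+r)$, and let $N=\lfloor t_0/(4r)\rfloor$. Apply Lemma \ref{mart} to $\fD_ru(s,y+ir)$, $0\le i<N$, with the initial values $\fD_rI_0(s,y+ir)$. On $E$, each quadratic variation is at least $cr^{2H}$, by \eqref{two} and \eqref{edge}. By \eqref{loc} their sum is at most $C(K+Nr^{2H})\ls Nr^{2H}$. So the error term satisfies $\langle X\rangle\le Cr^{2H+1}$ on $E$. Stopping it when its quadratic variation exceeds this bound gives $\EE[\1_E|X|]\ls r^{H+1/2}$. For small $r$ we conclude that
\[
\EE\Big[\1_E\frac1N\sum_{i<N}|\fD_ru(s,y+ir)|\Big]\gs r^H.
\]
By the Cauchy--Schwarz inequality and integration in $y$,
\[
\EE\Big[\1_E\int_{x_0}^{x_0+Nr}|\fD_ru(s,y)|^2dy\Big]\gs r^{2H}.
\]
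The function $r^{4H-2}$ is not integrable at $0$, so $\EE\big(\1_E[u(s)]_{J_s}^2\big)=\infty$ for all $s\in[t_0/4,t_0/2]$. This is a contradiction.
\end{proof}

\appendix

\section{A lemma on stochastic integrals with small overlap}\label{aA}

The following bound needs no independence, and its main term does not involve any upper bound on the quadratic variations.

\begin{lem}\label{mart}
Let $0<H\le\frac12$, $\rho>0$ and $M^i=m_i+\int_0^T\int_\RR f_i\,dW$ for $1\le i\le N$, with $m_i\in\RR$. Suppose that at a.e.\ $(s,y)$ at most two of the $f_i$ are nonzero. Then there is a stochastic integral $X$ with $\langle X\rangle\le4N^{-2}\sum_i\langle M^i\rangle$ such that
\[
\frac1N\sum_i|M^i|\ge\frac\rho2+X\qquad\text{on the event }\Big\{\min_i\langle M^i\rangle\ge\rho^2\Big\}.
\]
The same holds for sums of such integrals against two independent noises.
\end{lem}

\begin{proof}
Let $\psi(p,m)=\EE|m+\sqrt p\,\mathcal N|$, where $\mathcal N$ is standard normal and $p>0$. Then
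\[
\partial_p\psi=\tfrac12\partial_m^2\psi\ge0,\qquad |\partial_m\psi|\le1,\qquad \sqrt{2p/\pi}\le\psi\le|m|+\sqrt{2p/\pi}.
\]
Let $M^i_s$ be the local martingale associated with $M^i$, and put $p^i_s=\rho^2/9+(\rho^2-\langle M^i\rangle_s)_+$. Since $dp^i\ge-d\langle M^i\rangle$, It\^o's formula gives
\[
\psi(p^i_T,M^i)\ge\psi(p^i_0,m_i)+\int_0^Tc_i\,dM^i,\qquad c_i=\partial_m\psi(p^i,M^i).
\]
If $\langle M^i\rangle\ge\rho^2$, then $p_T^i=\rho^2/9$, while $p_0^i\ge\rho^2$. Therefore
\[
|M^i|\ge\tfrac23\sqrt{2/\pi}\,\rho+\int_0^Tc_i\,dM^i\ge\frac\rho2+\int_0^Tc_i\,dM^i.
\]
Take $X=N^{-1}\sum_i\int_0^Tc_i\,dM^i$. For a.e.\ pair $y,y'$, at most four indices satisfy $f_i(s,y)\ne f_i(s,y')$. The Cauchy--Schwarz inequality gives $\|\sum_ic_if_i\|_\HH^2\le4\sum_i\|f_i\|_\HH^2$, and this is also clear for $\HH=L^2$. With two independent noises the quadratic variations add.
\end{proof}

\section{Proof of Lemma \ref{phase}}\label{aB}

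Let $B_z$ be the event that $z$ is good and that, at $z$,
\[
|u|\le t^{\nu-\eta},\qquad |w|\le S,\qquad |g'(u)-g'(v)|<t^6A\lambda.
\]
By \eqref{U}, it suffices to prove for each cell $Q$ and each $q\ge2$ that
\begin{equation}\label{goal}
\Big\|\int_Q\1_{B_z}dz\Big\|_q\ls t^2|Q|.
\end{equation}

\smallskip\noindent\textbf{Step 1: isolating a Gaussian variable.} Put $\delta=t^{10}\lambda^{-\mu}$, so that $\ell\le\delta\le t^{500}$. For $z=(s,y)\in Q$ we have $s-\delta>\tau$. Write
\[
u(z)=\bar u+\zeta+e_u,\qquad v(z)=\bar v+\zeta+e_v.
\]
Here $\bar u,\bar v$ are the parts of the stochastic integrals up to time $s-\delta$. The terms $\zeta,e_u,e_v$ are the integrals of $G_z$, $G_zg(u)$, $G_zg(v)$ against $W$ over $[s-\delta,s]$. The variable $\zeta$ is centered Gaussian with standard deviation $c\delta^\nu$, and it is independent of $\cF_{s-\delta}$. By \eqref{ub2} and $\delta\ge\ell$,
\[
\|e_u\|_q+\|e_v\|_q\ls\delta S=t^{10}/\lambda.
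\]
So the event $E_z=\{|e_u|+|e_v|\le t^9/\lambda,\ |\zeta|\le\delta^\nu/t\}$ holds w.h.p.

\smallskip\noindent\textbf{Step 2: the conditional probability.} We claim that
\begin{equation}\label{cond}
\PP(B_z\cap E_z\mid\cF_{s-\delta})\ls t^2.
\end{equation}
By \eqref{small}, the left side vanishes unless
\[
\tfrac12t^{\nu+\eta}\le|\bar u|\le2t^{\nu-\eta},\qquad \tfrac12hS\le|\bar u-\bar v|\le2S.
\]
Fix such values. Since $g$ is even near $0$, we may assume $\bar u>0$. Let $\phi(x)=x^{-b}$. For small $x>0$,
\[
g'(x)=bx^{a-b-1}\big(\sin\phi(x)+O(x^b)\big).
\]
On $B_z\cap E_z$ we have $u^{a-b-1}\ge tA\lambda$, and both $|w|/u$ and $u^b$ are at most $t^{100}$. Hence $|\sin\phi(u)-\sin\phi(v)|\ls t^5$. Since $|\phi'|\ls\lambda/t$ in the relevant range, removing $e_u$ and $e_v$ changes the phases by $O(t^8)$. Put
\[
\psi_\pm(\zeta)=\tfrac12\big(\phi(\bar u+\zeta)\pm\phi(\bar v+\zeta)\big).
\]
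We obtain $|\cos\psi_+(\zeta)\sin\psi_-(\zeta)|\ls t^5$. So one of $\psi_\pm(\zeta)$ lies within $t^2$ of $\frac\pi2\mathbb Z$.

Both $\delta^\nu/t$ and $S$ are negligible compared with $\bar u$. On the interval $|\zeta|\le\delta^\nu/t$, each of $\psi_\pm'$ therefore has constant sign and varies by a bounded factor. Moreover, $|\psi_+'|\gs t\lambda$, and the mean value theorem gives $|\psi_-'|\gs hS\,t\lambda$. In both cases
\begin{equation}\label{deph}
\delta^\nu|\psi_\pm'|\gs t^{111}\lambda^{\mu(1-\nu)}=t^{111}\lambda^{\mu\beta}\ge1.
\end{equation}
Let $m$ be the minimum of $|\psi_\pm'|$ on the interval. The set where $\psi_\pm$ is within $t^2$ of $\frac\pi2\mathbb Z$ is a union of intervals of length $O(t^2/m)$, separated by gaps of length at least $c/m$. The density of $\zeta$ is unimodal and at most $C\delta^{-\nu}$. So this set has probability $O\big(t^2(1+(m\delta^\nu)^{-1})\big)=O(t^2)$, which proves \eqref{cond}.

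\smallskip\noindent\textbf{Step 3: averaging in time.} Consider the points $z_j=(s+j\delta,y)$ that lie in $Q$. Their number $n$ is comparable to $h^4/\delta\ge t^{-100}$. The variables
\[
\1_{B_{z_j}\cap E_{z_j}}-\PP\big(B_{z_j}\cap E_{z_j}\mid\cF_{s+(j-1)\delta}\big)
\]
are bounded martingale differences. Burkholder's inequality, \eqref{cond} and Step 1 give
\[
\Big\|\frac1n\sum_j\1_{B_{z_j}}\Big\|_q\ls t^2+n^{-1/2}\ls t^2.
\]
Integrate over $y$, and over $s$ in an interval of length $\delta$. Minkowski's inequality yields \eqref{goal}. \qed

\section{Space-time white noise}\label{aC}

\begin{proof}[Proof of Theorem \ref{T4}]
We may assume $\gamma\ge\frac34$. Keep the notation of Section \ref{s5}. Now $\beta=0$, $\nu=1$, $\mu=1-\gamma\le\frac14$ and $S=A$. Replace \eqref{bcond} by $(b+1)\mu\ge500$. Then \eqref{small} holds with $\lambda^{-\mu}$ in place of $\lambda^{-\mu\beta}$.

Only \eqref{deph} used $\beta>0$ in an essential way, and we restore it by modulating the frequency. Let $\phi$ be a function on $(0,1)$ with
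\[
\phi'(x)=-x^{-b-1}\big(1+\operatorname{dist}(x^{-200},\mathbb Z)\big).
\]
Let $g(x)=|x|^a\sin\phi(|x|)$ near $0$, cut off smoothly so that $|g|\le\frac12$, and put $\sigma=1+g$. The first two bounds in \eqref{gb} hold, and they imply $g\in C^\gamma$. The corners of $\phi'$ near a small $x$ are at least $cx^{201}$ apart. Between consecutive corners, $\phi''$ has constant sign and $|\phi''(x)|$ is comparable to $x^{-b-202}$.

Since $\sigma$ is bounded, $\|\1_J\sigma(u)\|_\HH\ls|J|^{1/2}$. This replaces \eqref{nem}, and gives Propositions \ref{apriori} and \ref{exist} with $\alpha=\frac12$. The bounds \eqref{inc} and \eqref{edge} hold in $L^2$, and \eqref{ub2} follows from $|g(x)|\ls|x|^a$ alone. So Lemma \ref{upper}, \eqref{U} and Lemma \ref{line} are unchanged.

We claim that Lemma \ref{phase} holds with the inequality $|g(u)-g(v)|<t^6A$ in place of $|g'(u)-g'(v)|<t^6A\lambda$. Steps 1 and 3 of Appendix \ref{aB} are unchanged. In Step 2 we have $u^a\ge tA$ and
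\[
g(u)-g(v)=u^a\big(\sin\phi(u)-\sin\phi(v)+O(|w|/u)\big).
\]
So again one of $\psi_\pm(\zeta)$ lies within $t^2$ of $\frac\pi2\mathbb Z$. For $|\zeta|\le\delta/t$, the points $\bar u+\zeta$ and $\bar v+\zeta$ stay in an interval of length $O(t^{499})$. This interval contains at most one corner, since the corners there are at least $ct^{202}$ apart. Discard those $\zeta$ for which the corner lies between the two points. They have probability $O(S/\delta)=O(t^{-10}\lambda^{2\mu-1})=O(t^2)$. At most two intervals remain. On each of them $\psi_\pm'$ has constant sign and varies by a bounded factor, and
\[
\delta|\psi_+'|\gs\delta t\lambda\ge1,\qquad \delta|\psi_-'|\gs\delta\,hS\,t\lambda\,\bar u^{-201}\gs t^{111-200}\ge1.
\]
This replaces \eqref{deph} and proves the claim.

It follows that w.h.p.\ every cell of good points satisfies $\int_QF^2dz\gs t^{12}S^2|Q|$. Use this in place of Lemma \ref{energy}, with $\|F(s')\|^2_{L^2(J(s'))}$ as the integrand in \eqref{qv}. In Step 3 of Proposition \ref{step}, the inequality $4H>\nu+\eta$ still holds. That proposition and the proof of Theorem \ref{T3} then apply without further change.
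\end{proof}

\end{document}
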